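\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\Nov}{\operatorname{Nov}}

\title{Fibered covers of every large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every orientable hyperbolic three-manifold of finite volume, and so every hyperbolic knot complement, has a fibered cover of degree $n$ for all sufficiently large $n$. The main step is to prove that, for each prime $p$, a torsion-free cubulated hyperbolic group has a subgroup of index prime to $p$ which embeds in a right-angled Artin group.
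\end{abstract}

\section{Introduction}

Call a three-manifold {\it fibered} if it is a surface bundle over the circle, and {\it virtually fibered} if one of its finite covers is. Throughout, hyperbolic three-manifolds are orientable and have finite volume, and covers are connected. Thurston asked in \cite{Th82} whether all hyperbolic three-manifolds are virtually fibered. The early evidence came from explicit covers. Walsh \cite{Wa} showed that two-bridge and spherical Montesinos knot complements are covered by great circle link complements, which fiber, and Agol, Boyer and Zhang \cite{ABZ} treated further Montesinos links. The question was settled by Agol \cite{Ag08, Ag13} and Wise \cite{Wi}. They first find a finite cover whose fundamental group embeds in a right-angled Artin group, and then a fibered manifold in a tower of abelian covers above it.

This leaves open which degrees occur. Kim and Sun \cite{KiS} give lower bounds for the degree of a fibered cover, and Agol and Stover \cite{AS} find fibered covers in congruence towers over certain arithmetic manifolds. Walsh's covers factor through the double branched cover, so their degrees are even, and the general theory says nothing about the prime factors of the degree. As far as we know, it was open whether every hyperbolic knot complement has a fibered cover of odd degree. Such restrictions do occur in other geometries. The flat Hantzsche--Wendt manifold is covered by the three-torus, but its covers of odd degree all have holonomy $(\Z/2)^2$ and first Betti number zero. Our main theorem says that for a hyperbolic manifold only finitely many degrees are missed.

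\vskip .1 in
{\bf Theorem \ref{everydegree}} {\it Every hyperbolic three-manifold has a fibered cover of degree $n$ for all sufficiently large $n$.}
\vskip .1 in

In particular there are fibered covers of every large prime degree, and these factor through no intermediate cover. Theorem \ref{everydegree} is proven in section \ref{adding}, by cutting and regluing fibered covers so that their degrees add. The summands need to have degrees with no common factor, and they come from the following refinement of the virtual fibering theorem, proven in section \ref{primetop}.

\vskip .1 in
{\bf Theorem \ref{pfiber}} {\it Let $M$ be a hyperbolic three-manifold, $\phi \in H^1(M;\Q)$ and $p$ a prime. Then $M$ has a cover of degree prime to $p$ in which the pull-back of $\phi$ is a limit of fibered classes.}
\vskip .1 in

This in turn rests on a theorem about groups. We call a group {\it cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

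\vskip .1 in
{\bf Theorem \ref{praag}} {\it Let $\Gamma$ be a torsion-free cubulated hyperbolic group and $p$ a prime. Then $\Gamma$ has a subgroup of finite index prime to $p$ which embeds in a right-angled Artin group.}
\vskip .1 in

Without the condition on the index this is due to Agol \cite{Ag13} and Haglund and Wise \cite{HW}, and we use their result. The subgroup in Theorem \ref{praag} is the preimage of a Sylow $p$-subgroup $P$ of a finite quotient. Dividing a special cube complex by $P$ identifies hyperplanes and creates new crossings. We make these defects sparse by going down a tower of $q$-group covers, for a prime $q \neq p$, which does not enlarge $P$. The proof occupies sections \ref{walls} to \ref{sylow}. Section \ref{questions} lists some questions that remain.

\section{Walls and labels}\label{walls}

In sections \ref{walls} to \ref{sylow} we fix distinct primes $p$ and $q$, and a torsion-free hyperbolic group $\Gamma$ acting properly and cocompactly on a CAT(0) cube complex $C$ of dimension $D\geq 1$. We call the hyperplanes of $C$ {\it walls}. After subdividing $C$, we may co-orient the walls $\Gamma$-invariantly. Paths and distances are taken in the one-skeleton, whose triangles are $\delta$-slim for some integer $\delta$.

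Recall that the carrier of a wall is convex and that a geodesic is dual to each wall at most once. A wall {\it separates} $V$ from $V'$ if it is disjoint from both and has them on opposite sides. A shortest path between the carriers of $V$ and $V'$ is dual to exactly the walls that separate them. We write $d(V,V')$ for its length. Put $L_0 = 4\delta+2$. Since geodesic quadrilaterals are $2\delta$-slim, we have:
\begin{itemize}
\item[(W1)] If $d(V,V') \geq L_0$, the stabilizers of $V$ and $V'$ intersect trivially.
\item[(W2)] If $U$ and $U'$ each cross both $V$ and $V'$, then $d(V,V')<L_0$ or $d(U,U')<L_0$.
\end{itemize}
For (W1), use a segment joining the two carriers and its translate by a high power of an element fixing both walls. For (W2), use a quadrilateral with one side in each carrier.

For walls dual to an oriented geodesic, write $V<V'$ if $V$ comes first and does not cross $V'$. This is a partial order whose antichains have at most $D$ elements. By Dilworth's theorem, a geodesic of length $Dk$ is dual to a chain of $k$ walls. Put
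$$L_1 = D(L_0+2), \qquad c = D(L_1+1), \qquad r = 8c.$$

\begin{definition} Two walls are {\it far} if $d(V,V')\geq L_1$. A {\it far chain} is a chain $V_1<\dots<V_k$ of pairwise far walls.
\end{definition}

A geodesic of length at least $ck$ is dual to a far chain of $k$ walls. Also, if $V$ and $V'$ are far, then among the walls separating them there are two whose distance lies in $[L_0,L_1]$.

Let $\Gamma_0$ be a normal subgroup of finite index, and $G=\Gamma/\Gamma_0$. The {\it label} of a wall is its $\Gamma_0$-orbit. Two labels are {\it adjacent} if they are the labels of crossing walls. The group $G$ acts on the resulting graph of labels. In what follows, the identity counts as an element of $p$-power order.

\begin{lemma}\label{labels}
We can choose $\Gamma_0$ so that $C/\Gamma_0$ is special and the following hold.
\begin{enumerate}
\item If $d(V,V')$ and $d(U,U')$ lie in $[L_0,L_1]$, then the labels of $U$ and $U'$ are not both adjacent to both the labels of $V$ and $V'$.
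\item Suppose that $V,V',U,U'$ are dual to a path of length at most $c(r+6)$, that $V$ and $V'$ are far, and that $U\neq V$. Then no element of $G$ of $p$-power order takes the labels of $V,V'$ to those of $U,U'$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Ag13, HW}, some finite cover of $C/\Gamma$ is special and quasiconvex subgroups of $\Gamma$ are separable. Hence every finite product of cosets of quasiconvex subgroups is closed in the profinite topology \cite{Mi06}. Wall stabilizers are quasiconvex. All of the required properties pass to smaller $\Gamma_0$, so we may arrange them one at a time.

Given two pairs of walls, let $T=\{g : gV=U\}$ and $T'=\{g : gV'=U'\}$. If $T\cap T'$ is empty, then $T^{-1}T'$ is a closed set which omits $1$. When $\Gamma_0$ misses this set, no element of $G$ takes the labels of the first pair to those of the second.

There are finitely many orbits of quadruples as in (2), and we have just dealt with those for which $T\cap T'$ is empty. For the others, $T=gQ$ and $T'=gQ'$, where $g\neq 1$ and $Q,Q'$ are the stabilizers of $V,V'$. Right-angled Artin groups are residually finite $q$-groups, and $g$ has infinite order. So there is a finite quotient $\Gamma/\Gamma'$ in which the order of $g$ is divisible by $q$. The set $(Q - \Gamma')Q'$ is closed, and omits $1$ by (W1). Choose $\Gamma_0\leq \Gamma'$ missing it. An element of $G$ in the images of both $T$ and $T'$ then maps to $g\Gamma'$, so its order is not a power of $p$.

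For (1), note that there are finitely many orbits of pairs at distance at most $L_1$. By the second paragraph there is a normal subgroup $\Gamma_1$ of finite index such that the distance of such a pair is determined by its $\Gamma_1$-labels. Fix a wall $V$ and three $\Gamma_1$-labels. Consider the set of $g\in\Gamma_1$ for which there is a sequence of walls $V,U,V',U',gV$, each crossing the next, whose middle terms have the given labels. The $\Gamma_1$-stabilizer of a wall has finitely many orbits on the walls crossing it. So this set is a finite union of products of cosets of such stabilizers, and is closed. Up to conjugacy there are finitely many of these sets. Choose $\Gamma_0\leq\Gamma_1$ missing those that omit $1$. Then each closed walk of length four in the graph of $\Gamma_0$-labels has the same $\Gamma_1$-labels as a closed sequence of four crossing walls of $C$. Now (1) follows from (W2).
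\end{proof}

Fix such a $\Gamma_0$, and let $A$ be the right-angled Artin group on the graph of labels. Choose a base vertex $o$ of $C$. Reading signed labels along paths from $o$ sends each vertex $y$ to an element $\iota(y)\in A$. Since $C/\Gamma_0$ is special, this identifies $C$ with a convex subcomplex of the universal cover of the Salvetti complex of $A$ \cite{HW}. The identification is equivariant for the homomorphism
$$\Gamma\to A\rtimes G, \qquad g\mapsto(\iota(go),\, g\Gamma_0).$$

\section{Hyperplanes in the pro-$q$ completion}\label{proq}

Let $A_1>A_2>\cdots$ be a cofinal sequence of characteristic subgroups of $q$-power index in $A$, and let $\Ah=\varprojlim A/A_n$. It contains $A$. For a label $v$, let $\Ah(v)$ be the closed subgroup generated by the labels adjacent to $v$.

\begin{definition}
For $s\in\Ah$ and a label $v$, there is an {\it edge} from $s$ to $sv$. The {\it hyperplane} dual to this edge is the pair $(v, s\Ah(v))$. Its negative and positive {\it sides} are $s\Ah(v)$ and $sv\Ah(v)$. Two hyperplanes {\it cross} if their labels are adjacent and their negative sides intersect. They {\it meet} if they cross or are equal.
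\end{definition}

If two hyperplanes cross, each side of one intersects each side of the other. The group $\Ah\rtimes G$ acts on hyperplanes, preserving crossing and the signs of sides. We make the same definitions in each $A/A_n$.

Each wall of $C$ determines a hyperplane. Two walls are equal, or cross, as hyperplanes exactly when they are equal, or cross, in $C$. To see this we use commuting retractions, as in \cite{Mi12}. Let $r_I$ be the retraction of $A$ onto the subgroup $A_I$ generated by a set $I$ of labels. Then $A_I$ is defined by the equation $s=r_I(s)$, and $A_IA_J$ by the equation $s=r_I(s)\,r_{I\cap J}(s)^{-1}r_J(s)$. These equations persist in $\Ah$, so both sets are closed in $A$. The claim now follows from the convexity of $C$. From now on we regard walls as hyperplanes.

A {\it route} is a finite sequence of points of $\Ah$ in which each step either traverses an edge or {\it slides} along a hyperplane $h$, meaning that its two ends lie in the same side of $h$. Any two points in the sides of $h$ are joined by a slide and at most one edge dual to $h$. We call this {\it following} $h$.

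\begin{lemma}\label{parity}
Suppose that a hyperplane $U$ crosses none of the hyperplanes along which a closed route slides. Then the number of steps which traverse an edge dual to $U$ is not one.
\end{lemma}

\begin{proof}
Disjoint closed subsets of $\Ah$ have disjoint images in $A/A_n$ for large $n$. So choose $n$ such that, in $A/A_n$, the hyperplane $U$ still crosses none of those along which the route slides, and is still distinct from the other hyperplanes dual to its edges. Let $F$ be the $\mathbb{F}_q$-vector space on the hyperplanes of $A/A_n$, and let $h_v$ be dual to the edge from $1$ to $v$. Labels adjacent to $v$ fix $h_v$, so $v\mapsto (h_v,v)$ defines a homomorphism $A\to F\rtimes A/A_n$. The target is a finite $q$-group, so this extends continuously to $\Ah$.

Let $f(s)$ be the coefficient of $U$ in the image of $s$. Then $f$ changes by $\pm1$ along an edge which is dual to $U$ in $A/A_n$, and does not change along other edges. An edge within a side of $h$ is dual to a hyperplane crossing $h$. So by continuity $f$ does not change along the slides. The total change around the route is zero.
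\end{proof}

\begin{lemma}\label{between}
Let $V$ and $V'$ be disjoint walls.
\begin{enumerate}
\item A hyperplane which crosses $V$ and $V'$ crosses every wall separating them.
\item Let $\tau\in\Ah\rtimes G$ be such that $\tau V$ and $\tau V'$ are walls. Then $\tau$ takes walls separating $V$ from $V'$ to walls separating $\tau V$ from $\tau V'$. It takes the side of $V$ facing $V'$ to the side of $\tau V$ facing $\tau V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a shortest path between the carriers of $V$ and $V'$, and let $U$ be dual to $w$. For (1), close up $w$ by sliding along $V'$, the given hyperplane, and $V$, and apply Lemma \ref{parity} to $U$. For (2), let $w'$ be a shortest path between the carriers of $\tau V$ and $\tau V'$. Join the ends of $\tau w$ to those of $w'$ by following $\tau V$ and $\tau V'$. Lemma \ref{parity} applied to $\tau U$ shows that it is dual to $w'$. Applied to $\tau V$, it shows that no edge was needed in following $\tau V$.
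\end{proof}

\begin{lemma}\label{nosquare}
Let $\tau\in\Ah\rtimes G$.
\begin{enumerate}
\item If $V,V'$ are far and $U,U'$ are far, then $\tau U$ and $\tau U'$ do not both cross both $V$ and $V'$.
\item Let $V_1<\dots<V_k$ be a far chain dual to a geodesic, with $k\geq4$. If $\tau V_1$ and $\tau V_2$ are dual to the geodesic after $V_k$, then $d(V_j,\tau V_j)\geq k-3$ for $j=1$ or $j=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (1) fails. By Lemma \ref{between}(1) we may replace $V,V'$ by two walls separating them whose distance lies in $[L_0,L_1]$. Applying $\tau^{-1}$, we may then do the same for $U,U'$. The labels of $\tau U,\tau U'$ are those of $gU,gU'$, where $g\in\Gamma$ has the same image in $G$ as $\tau$. This contradicts Lemma \ref{labels}(1).

In (2), some $\tau V_j$ with $j\leq 2$ fails to cross $V_{k-1}$ or $V_k$, by (1). Then $V_3,\dots,V_{k-1}$ separate $V_j$ from $\tau V_j$.
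\end{proof}

An isometry $\sigma$ of finite order of a tree folds the segment from $y$ to $\sigma y$ about its midpoint. The next lemma is a substitute for this fact.

\begin{lemma}\label{fold}
Let $\sigma\in\Ah\rtimes G$ have finite order, and let $V$ and $\sigma V$ be walls. Let $w$ be a shortest path from the carrier of $V$ to that of $\sigma V$, and let $U<U'$ be dual to $w$. Then one of the following holds.
\begin{itemize}
\item[(a)] $\sigma U$ crosses $U'$.
\item[(b)] $\sigma U$ is dual to $w$, no earlier than $U'$.
\item[(c)] $\sigma^{-1}U'$ is dual to $w$, no later than $U$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $w=w_-\,e\,w_+$, where $e$ is dual to $U$. Let $R$ be the route which traverses $w_+$, follows $\sigma V$, and traverses $\sigma w_-$. It joins the end of $e$ to the start of $\sigma e$. We claim that
$$\text{(i) $U$ meets $\sigma U$, or \ (ii) $\sigma U$ is dual to $w_+$, or \ (iii) $U$ is dual to $\sigma w_-$.}$$

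Suppose not. Put $U_i=\sigma^iU$, $e_i=\sigma^ie$ and $R_i=\sigma^iR$. Say that a hyperplane {\it touches} $R_i$ if it is dual to $\sigma^iw_+$ or to $\sigma^{i+1}w_-$, or meets $\sigma^{i+1}V$. Since $U$ separates $V$ from $\sigma V$, our supposition says that $U_i$ touches neither $R_{i-1}$ nor $R_i$, and does not meet $U_{i\pm1}$. Choose $i<j$, with $j-i$ minimal, such that $U_i$ meets $U_j$ or touches $R_j$. Such a pair exists because $\sigma$ has finite order.

Travel along $R_i\,e_{i+1}R_{i+1}\cdots$ as far as the edge or hyperplane where this happens. Follow that hyperplane to $U_i$ if necessary, and then follow $U_i$ back to the start. This closed route traverses $e_{i+1}$. By minimality, $U_{i+1}$ neither meets $U_k$ nor touches $R_k$ for $i+2\leq k\leq j$. It also does not meet $U_i$ or touch $R_i$ or $R_{i+1}$. This contradicts Lemma \ref{parity} for $U_{i+1}$, and proves the claim.

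Now suppose that (a), (b) and (c) all fail. Then $U'$ meets none of $U$, $\sigma U$ and $\sigma V$. It is dual once to $w_+$ and is not dual to $\sigma w_-$. In case (i), close up $R$ by following $\sigma U$ and $U$. In case (ii), the edge of $w_+$ dual to $\sigma U$ precedes $U'$, and we close up the part of $R$ after this edge by following $\sigma U$. In case (iii), close up the part of $R$ before the edge dual to $U$ by following $U$. Each of these routes contradicts Lemma \ref{parity} for $U'$.
\end{proof}

\begin{lemma}\label{short}
Let $\sigma\in\Ah\rtimes G$ have $p$-power order.
\begin{enumerate}
\item If $V$ and $\sigma V$ are walls, then $d(V,\sigma V)<r$.
\item A far chain dual to a geodesic $\gamma$ has fewer than $2r+6$ members $V$ such that $\gamma$ crosses $V$ and $\sigma V$ with opposite signs.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a counterexample $(\sigma,V)$ to (1) with $d=d(V,\sigma V)$ minimal, and let $w$ be as in Lemma \ref{fold}. It is dual to a far chain $U_1<\dots<U_m$ with $m=\lfloor d/c\rfloor\geq8$. By Lemma \ref{nosquare}(1) there are $U\in\{U_3,U_4\}$ and $U'\in\{U_{m-3},U_{m-2}\}$ for which (a) fails. Replacing $(\sigma, V)$ by $(\sigma^{-1},\sigma V)$ and reversing $w$ exchanges (b) and (c). So we may assume that $\sigma U$ is dual to $w$, no earlier than $U_{m-3}$.

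The walls $U_1$ and $U_2$ separate $V$ from $U$. By Lemma \ref{between}(2), $\sigma U_1$ and $\sigma U_2$ are walls separating $\sigma V$ from $\sigma U$, so they are dual to $w$ after $U_{m-3}$. By Lemma \ref{nosquare}(2), for $j=1$ or $j=2$,
$$m-6\leq d(U_j,\sigma U_j)<d.$$
Minimality gives $m-6<r$, and so $d<c(r+6)$. Now $U_1,U_2,\sigma U_1,\sigma U_2$ and the image of $\sigma$ in $G$ contradict Lemma \ref{labels}(2).

For (2), put $k=r+3$ and suppose that $V_1<\dots<V_{2k}$ are such members. The element $\sigma$ takes the forward side of $V_i$ to the backward side of $\sigma V_i$. By Lemma \ref{between}(2), the walls $\sigma V_i$ therefore occur along $\gamma$ in the reverse order. So either $\sigma V_k$ comes after $V_k$, or $\sigma V_{k+1}$ comes before $V_{k+1}$. Reversing $\gamma$ if necessary, assume the former. Then $\sigma V_1$ and $\sigma V_2$ come after $V_k$, and Lemma \ref{nosquare}(2) contradicts (1).
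\end{proof}

\section{Subgroups of index prime to $p$}\label{sylow}

\begin{theorem}\label{praag}
Let $\Gamma$ be a torsion-free cubulated hyperbolic group and $p$ a prime. Then $\Gamma$ has a subgroup of finite index prime to $p$ which embeds in a right-angled Artin group.
\end{theorem}

\begin{proof}
Choose an integer $N$ with
\begin{equation}\label{count}
N/4+|G|(2r+6)+16\,|G|\sqrt N<N.
\end{equation}
Let $E_n=(A/A_n)\rtimes G$. We claim that for large $n$, Lemmas \ref{nosquare}(1) and \ref{short}(2) hold for the action of $E_n$ on the hyperplanes of $A/A_n$, provided that all the walls involved are dual to one geodesic of length at most $6cN$. Indeed, there are finitely many $\Gamma$-orbits of such configurations of walls. For a fixed configuration, a counterexample is an element of $E_n$ satisfying a list of crossings or of equalities, and in the second case having $p$-power order, which then divides $|G|$. These conditions pass from $E_{n+1}$ to $E_n$. An inverse limit of nonempty finite sets is nonempty, so counterexamples for all $n$ would give one in $\Ah\rtimes G$.

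Fix such an $n$. Let $P$ be a Sylow $p$-subgroup of the image of $\Gamma$ in $E_n$, and let $H$ be its preimage in $\Gamma$. Then $H$ has index prime to $p$, and $|P|\leq|G|$.

Let $B$ be the right-angled Artin group whose generators are the $P$-orbits of hyperplanes of $A/A_n$, two distinct orbits being adjacent if they contain crossing hyperplanes. Each wall determines a generator, and this assignment is $H$-invariant. Crossing walls determine adjacent or equal generators. So reading signed generators along a path from $o$ to $ho$ defines a homomorphism $H\to B$. We will show that a geodesic $\gamma$ of length at least $cN$ reads a nontrivial element. The kernel is then finite, and hence trivial.

Suppose that $\gamma$ reads the identity. The word can be reduced to the empty word by repeatedly deleting two mutually inverse letters, whose generator is adjacent to those of all the remaining letters between them. This matches the letters in {\it pairs}, and two pairs which interlace have adjacent generators.

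Divide $\gamma$ into {\it windows} of lengths between $cN$ and $2cN$. In each window mark the letters of a far chain of $N$ walls. Call a generator {\it tangent} to a window if it is adjacent to the generators of at least $N/4$ of its marked letters. Let $J$ and $J'$ be neighboring windows. For $\sigma\in P$, join a marked wall $V$ of $J$ to a marked wall $U$ of $J'$ if $\sigma V$ crosses $U$ in $A/A_n$. This bipartite graph has no four-cycle, so it has at most $2N^{3/2}$ edges by the K\H{o}v\'ari--S\'os--Tur\'an bound. Summing over $P$, we see that at most $8|G|\sqrt N$ marked letters of $J$ have a generator tangent to $J'$.

Call a pair {\it wide} if its two letters enclose a window to which its generator is not tangent. If there is a wide pair, choose one whose letters are as close together as possible, and let $J$ be such a window. All but at most $N/4$ marked letters of $J$ are then matched inside the chosen pair, so their own pairs are not wide. If there is no wide pair, let $J$ be any window.

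Consider a marked letter of $J$ whose pair is not wide. Its partner may lie in $J$ or in a neighboring window. By the finite form of Lemma \ref{short}(2), applied to each element of $P$, this accounts for at most $|G|(2r+6)$ letters. Otherwise the pair encloses a neighboring window, and its generator is tangent to that window. This accounts for at most $16|G|\sqrt N$ letters. We have now counted all $N$ marked letters of $J$, which contradicts (\ref{count}).
\end{proof}

{\bf Remark:} We do not claim that $C/H$ is special. If $g\in\Gamma$ takes a wall $V$ to a wall crossing $V$, and $g^p$ fixes $V$, then every cover of $C/\Gamma$ of degree prime to $p$ has a hyperplane which crosses itself.

\section{Fibered covers of degree prime to $p$}\label{primetop}

We truncate cusps, so that our manifolds are compact with empty or toral boundary. A class in $H^1(X;\R)$ is {\it fibered} if it is represented by a closed one-form which is nonsingular on $X$ and on $\partial X$. We will use three standard facts about a hyperbolic manifold $X$.

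\begin{itemize}
\item[(F1)] The fibered classes form the open cones on some top-dimensional faces of the unit ball of the Thurston norm $x$, and the integral ones come from fibrations. The Euler class $e$ of such a cone satisfies $-e\leq x$, with equality exactly on the closure of the cone \cite{Th86}. The norm is multiplicative under finite covers \cite{Ga}. Hence if $x$ is affine on a convex set, and a relative interior point pulls back into the closure of a fibered cone of a finite cover, then the whole set does.
\item[(F2)] For $\psi: K\to\R$, let $\Nov(K,\psi)$ be the ring of formal rational combinations of elements of $K$ with only finitely many terms below any given value of $\psi$. If $H_*(X;\Nov(\pi_1X,\psi))=0$, then $\psi$ is fibered. This combines Sikorav's theorem (see \cite{Ki}) with \cite[Theorem E]{BNS}.
\item[(F3)] A finitely generated subgroup of $\pi_1X$ is geometrically finite unless it is virtually the group of a fiber in a finite cover; see \cite{AFW}. In particular it is geometrically finite if it lies in the kernel of a nonzero class which is not fibered.
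\end{itemize}

We also need Kielak's algebraic form of Agol's fibering criterion.

\begin{theorem}[\cite{Ki}]\label{kielak}
Let $K$ be a finitely generated subgroup of a right-angled Artin group, and $q$ a prime. Let $C_*$ be a finite complex of finitely generated free $\Q K$-modules whose $\ell^2$-Betti numbers vanish. Then there are a subgroup $K'$ of $q$-power index and an open subset of $H^1(K';\R)$, whose closure contains $H^1(K;\R)$, such that $\Nov(K',\psi)\otimes_{\Q K'}C_*$ is acyclic for every $\psi$ in this subset.
\end{theorem}

This is \cite[Theorem 5.2]{Ki}. Its proof takes $K'$ from any given chain of subgroups witnessing Agol's RFRS condition. Right-angled Artin groups, and hence their subgroups, have such chains in which every index is a power of $q$ \cite{KoS}.

\begin{theorem}\label{pfiber}
Let $M$ be a hyperbolic three-manifold, $\phi \in H^1(M;\Q)$ and $p$ a prime. Then $M$ has a cover of degree prime to $p$ in which the pull-back of $\phi$ is a limit of fibered classes.
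\end{theorem}

\begin{proof}
Fix a prime $q\neq p$. If $M$ is closed, then $\pi_1M$ is cubulated \cite{KM, BW}, so Theorem \ref{praag} applies. The resulting cover is $\ell^2$-acyclic, as is every hyperbolic three-manifold. Apply Theorem \ref{kielak} to its chain complex, and then (F2).

Suppose that $M$ has cusps. The classes which vanish on a given boundary torus form a proper subspace. So by (F1) we may replace $\phi$ by an integral class in an adjacent top-dimensional cone which is nonzero on every boundary torus. We may assume that $\phi$ is not fibered. Choose a norm-minimizing surface $\Sigma$ dual to $\phi$ which cuts $M$ into a taut sutured manifold $Y$. Let $\Sigma_+\subset\partial Y$ be the copy of $\Sigma$ whose co-orientation points outward. Each component of the pair $(Y,\Sigma_+)$ is $\ell^2$-acyclic, by Herrmann \cite{He}. The groups of the components of $Y$ lie in the kernel of $\phi$. So they contain no $\Z^2$, and they are geometrically finite by (F3).

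We claim that these groups inject into the group of some closed hyperbolic Dehn filling of $M$. Groves and Manning \cite[Section 4]{GM} show that for a relatively quasiconvex subgroup, the induced filling injects whenever the filling is sufficiently long and sufficiently wide. Here {\it wide} means that if $b$ lies in one of the finitely many peripheral subgroups of the subgroup, conjugated into a cusp group, and $s$ lies in a prescribed finite subset of that cusp group, then $bs$ lies in the filling kernel only when $s$ lies in the same peripheral subgroup as $b$. Our peripheral subgroups are cyclic. Choose long slopes having large intersection number with their generators. Then $bs$ lies in the filling kernel only when $bs=1$. So the filling is wide and the induced fillings are trivial, which proves the claim.

Apply Theorem \ref{praag} to the filled manifold, and pull the resulting cover back to $M$. We obtain a cover $X$ of degree prime to $p$, and a surjection of $\pi_1X$ onto a subgroup $K$ of a right-angled Artin group. Keep the names $\phi$, $\Sigma$ and $Y$ for the pull-backs. The surjection is injective on the group of each component of $Y$, so $C_*(Y,\Sigma_+;\Q K)$ is $\ell^2$-acyclic. By Theorem \ref{kielak}, after passing to a further cover of $q$-power degree there is a class $\psi$ on $K$ with $H_*(Y,\Sigma_+;\Nov(K,\psi))=0$. We regard $\psi$ as a class on $X$, and show that $\phi+\epsilon\psi$ is fibered for small $\epsilon>0$.

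Give $X$ a cell structure with $\Sigma$ a subcomplex. Each cell of $X$ comes from exactly one cell of $Y$ outside $\Sigma_+$. Number the pieces of the universal cover lying over $Y$ by integer {\it levels}, increasing by one across each lift of $\Sigma$. This gives each cell a level, equivariantly with respect to $\phi$. The boundary operator on $C_*(X;\Q\pi_1X)$ splits as $\partial=\partial_0+\partial_1$, where $\partial_0$ is the boundary operator of $(Y,\Sigma_+)$ and $\partial_1$ raises the level by one. Also give each cell a {\it height}, equivariantly with respect to $\psi$.

If $U$ is the group of a component of $Y$, then $\Nov(U,\psi)$ is a direct summand of $\Nov(K,\psi)$ as a $\Q U$-module. So the relative chain complex of that component is acyclic, hence contractible, over $\Nov(U,\psi)$. Truncate the contractions at a large height and induce them up to $\pi_1X$. This gives a level-preserving $\Q\pi_1X$-linear map $s$ with $\partial_0s+s\partial_0=1-\theta$, where $\theta$ preserves levels and raises heights by at least one. Then
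$$\partial s+s\partial=1-\theta+(\partial_1s+s\partial_1).$$
The last term raises the level by one and changes heights by a bounded amount. So for small $\epsilon>0$, both error terms increase the quantity $\text{level}+\epsilon\cdot\text{height}$ by a definite amount. Therefore $\partial s+s\partial$ is invertible over $\Nov(\pi_1X,\phi+\epsilon\psi)$. A complex with a null-homotopic automorphism is acyclic, and (F2) finishes the proof.
\end{proof}

\section{Adding fibered covers}\label{adding}

We now add covers by cutting them along a common surface and regluing crosswise. This is a three-dimensional version of the joining of coset diagrams used by Higman, Conder and Everitt; see \cite{Ev}. Surfaces transverse to the flow of a fibration were studied by Cooper, Long and Reid \cite{CLR}, and Sun \cite{Su} matches the restrictions of fibered classes of two manifolds by passing to covers.

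\begin{definition}
Let $\phi$ be a fibered class on a hyperbolic manifold $X$, with Euler class $e$. A {\it seam} of $(X,\phi)$ is a closed, connected, oriented, incompressible surface $S$ embedded in $X$, of genus at least two, such that $\pi_1S$ is geometrically finite and $e(S)=\chi(S)$.
\end{definition}

This depends only on the cone containing $\phi$. A seam is nonzero in $H_2(X,\partial X)$, so it is non-separating. Suppose that a closed surface $\Sigma$, with components of genus at least two, is norm-minimizing and has its class in the closure of the cone. Then every component satisfies $e(S)=\chi(S)$, since $-e(S)\leq-\chi(S)$ for each of them and equality holds for the sum.

\begin{lemma}\label{sum}
Let $X$ and $X'$ be covers of $M$ of degrees $d$ and $d'$, with fibered classes $\phi$ and $\phi'$. Suppose that an immersion $S\to M$ lifts to a seam of each, and that $\phi|_S=\phi'|_S$. Then cutting along these seams and regluing crosswise gives a cover $X''$ of degree $d+d'$ with a fibered class $\phi''$. The copies of $S$, and any given finite collection of seams of $X$ and $X'$ disjoint from $S$, are seams of $(X'',\phi'')$. The restrictions of the classes to these seams are unchanged.
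\end{lemma}

\begin{proof}
The cover $X''$ is connected because seams are non-separating. Represent $\phi$ by a nonsingular closed form $\omega$, which defines a taut foliation. The surface $S$ is not isotopic to a leaf, since it is geometrically finite. By the theorem of Roussarie and Thurston \cite[Theorem 4]{Th86}, we may isotope $\omega$ so that $S$ has only saddle tangencies with the foliation. Let $n_+$ and $n_-$ count the saddles at which the co-orientations agree and disagree. Then $n_++n_-=-\chi(S)$ and $n_+-n_-=-e(S)$, so $n_-=0$. Hence there is a vector field along $S$ which is positively transverse to $S$ and on which $\omega$ is positive. The same holds for a form $\omega'$ representing $\phi'$.

Extend the immersion to a collar $S\times[-1,1]$, with coordinate $t$. After further isotopies, and after shrinking the collar, we may assume that it embeds in both covers, that it misses the other given seams, and that $\omega$ and $\omega'$ are positive on $\partial/\partial t$. Since $\phi|_S=\phi'|_S$, on the collar we can write $\omega=\beta+dh$ and $\omega'=\beta+dh'$, where $\beta$ is a closed form pulled back from $S$. Let $\lambda(t)$ be nondecreasing, equal to $0$ near $-1$ and to $1$ near $1$. For a constant $\kappa>\max|h-h'|$, the function
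$$h''=(1-\lambda)h+\lambda(h'+\kappa)$$
has positive $t$-derivative. So $\beta+dh''$ is a nonsingular closed form which equals $\omega$ at one end of the collar and $\omega'$ at the other. Interpolate from $\omega'$ to $\omega$ in the same way on the second collar of $X''$. This gives the class $\phi''$. Nothing has changed near the other seams or near the ends of the collars, so the Euler numbers and the restricted classes are as claimed.
\end{proof}

\begin{lemma}\label{seams}
For each prime $p$, a hyperbolic three-manifold $M$ has a cover of degree prime to $p$ with a rational fibered class and a seam.
\end{lemma}

\begin{proof}
Apply Theorem \ref{praag} to $M$, or to a closed hyperbolic Dehn filling of $M$. A non-abelian subgroup of a right-angled Artin group maps onto the free group $F$ of rank two \cite{AM}. So $M$ has a cover of degree prime to $p$ whose group maps onto $F$. The cusp groups of this cover have cyclic images. Let $g_1,\dots,g_k$ generate the nontrivial ones. Choose a normal subgroup $F'$, whose index $m$ is a power of a prime $q \neq p$, such that each $g_i$ has order at least $k$ in $F/F'$. The conjugates of the groups $\langle g_i\rangle\cap F'$ fall into at most $m$ conjugacy classes of $F'$, while $F'$ has rank $m+1$. So some nonzero homomorphism $F'\to\Z$ kills all of them.

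On the corresponding cover we obtain a class $\eta$ which vanishes on the boundary. It is not fibered, since its kernel maps onto a free group of infinite rank. Choose a closed incompressible norm-minimizing surface dual to $\eta$, with components of genus at least two. These components are geometrically finite by (F3). Theorem \ref{pfiber} gives a further cover of degree prime to $p$ in which $\eta$ lies in the closure of a fibered cone. Every component of the preimage of the surface is a seam for that cone.
\end{proof}

\begin{lemma}\label{independent}
Let $S_1,\dots,S_k$, with $k\geq2$, be closed immersed $\pi_1$-injective surfaces of genus at least two in a hyperbolic manifold $X$. Suppose that they are geometrically finite and lift to embedded planes in $\HH$. Then they have disjoint embedded lifts to a finite cover whose group retracts onto the free product $\pi_1S_1*\dots*\pi_1S_k$ of the groups of these lifts.
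\end{lemma}

\begin{proof}
Each $\pi_1S_i$ has nonempty domain of discontinuity. So there is a half-space $B_i$ which is disjoint from its translates under $\pi_1S_i$ and from the plane covering $S_i$. Translating by high powers of suitable loxodromic elements of $\pi_1X$, we can make the complements of the $B_i$ pairwise disjoint. By ping-pong the conjugated surface groups generate their free product, and the surfaces embed disjointly in the corresponding cover. The free product is geometrically finite by (F3). It is therefore separable and a retract of a subgroup of finite index \cite{Ag13, Wi, CDW}; see \cite{AFW}. By separability, the surfaces embed disjointly in the cover given by a smaller subgroup of finite index containing the free product.
\end{proof}

\begin{theorem}\label{everydegree}
Every hyperbolic three-manifold has a fibered cover of degree $n$ for all sufficiently large $n$.
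\end{theorem}

\begin{proof}
Let $M$ be the manifold. By Lemma \ref{seams} there are covers $X_1,\dots,X_k$, with $k\geq2$, whose degrees $d_i$ have no common factor, with rational fibered classes $\phi_i$ and seams $S_i$. We will construct a fibered cover $Z$ containing disjoint lifts of all the $S_i$ as seams, whose class restricts to $\phi_i|_{S_i}$ on each. Repeated use of Lemma \ref{sum} then gives fibered covers of all the degrees
$$\deg Z+a_1d_1+\dots+a_kd_k,\qquad a_i\geq0,$$
and these include all large integers.

Apply Lemma \ref{independent} to the immersions $S_i\to M$, and call the resulting cover $Z_0$. Let $\eta$ be dual to the union $\Sigma$ of the lifts. We claim that $\Sigma$ is norm-minimizing. Compose the retraction with a representation in $\mathrm{PSL}_2\R$ which is Fuchsian on each free factor. With suitable orientations, this gives a flat circle bundle over $Z_0$ with Euler number $\chi(S_i)$ on $S_i$ and zero on each boundary torus. Since $\eta$ vanishes on the boundary, it has a closed norm-minimizing representative. The bundle has Euler number $\chi(\Sigma)$ on this representative, so the claim follows from the Milnor--Wood inequality.

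The retraction also gives a rational class $\psi$ on $Z_0$ which restricts to $\phi_i|_{S_i}$ on each $S_i$. The norm is affine on a ray $\{\psi+t\eta : t\geq t_0\}$. Take a rational $t>t_0$ and a finite cover $Z_1$ in which the pull-back $\zeta$ of $\psi+t\eta$ lies in the closure of a fibered cone. By (F1) the whole ray pulls back into this closure, and hence so does $\eta$. So if $S_i'$ is a component of the preimage of $S_i$, then $S_1',\dots,S_k'$ are disjoint seams for this cone. Since $\eta$ vanishes on $\Sigma$, the restriction of $\zeta$ to $S_i'$ is the pull-back of $\phi_i|_{S_i}$.

It remains to pass from $S_i'$ back to $S_i$, and from $\zeta$ to a fibered class. Apply Lemma \ref{independent} in $X_i$ to the two immersed surfaces $S_i'$ and $S_i$. This gives a cover $X_i'$ of $X_i$ with disjoint lifts of both, and these are seams for the pull-back of $\phi_i$. The restriction map
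$$H^1(X_i';\R)\to H^1(S_i';\R)\oplus H^1(S_i;\R)$$
is onto. So it takes the fibered cone containing the pull-back of $\phi_i$ to an open set containing $(\zeta|_{S_i'},\phi_i|_{S_i})$. Now choose $\zeta'$ in the fibered cone of $Z_1$, so close to $\zeta$ that this open set contains $(\zeta'|_{S_i'},\phi_i|_{S_i})$ for every $i$. Choose classes in the cones of the $X_i'$ with these restrictions. Using Lemma \ref{sum}, add $X_1',\dots,X_k'$ to $Z_1$ in turn along $S_1',\dots,S_k'$. The result is the required cover $Z$.
\end{proof}

\section{Further Questions}\label{questions}

Our proof uses separability and compactness at several points, and gives no estimate for the largest degree which is missed. For a two-bridge knot, Walsh's cover has degree twice the determinant.

\begin{question}
For a hyperbolic two-bridge knot, what is the smallest odd degree of a fibered cover, and what is the largest degree in which there is none?
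\end{question}

The covers in Theorem \ref{everydegree} have no reason to be link complements in $S^3$. So they do not bear on the question in \cite{Wa} of which knot complements are commensurable with great circle link complements.

In the cusped case we applied Theorem \ref{praag} only to Dehn fillings, because (W2) fails in the flats coming from the cusps. Essential tori cause the same difficulty.

\begin{question}
Does Theorem \ref{praag} hold for the groups of cusped hyperbolic three-manifolds? Does every satellite knot complement have fibered covers of all large degrees?
\end{question}

\end{document}
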